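\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\act}{\mathcal{A}}
\newcommand{\play}{\mathcal{N}}
\newcommand{\filter}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Gap}{Gap}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator*{\argmax}{arg\,max}
\DeclareMathOperator*{\argmin}{arg\,min}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}{Algorithm}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
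\newtheorem{example}{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Greedy learning with inertia]{Greedy learning with inertia\\ and correlated equilibrium in finite games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a learning rule for $N$-person games in which each player either repeats their current action or, with a fixed probability, switches to the alternative that they regret most. The rule has no smoothing, no step size and no fixed-point computation, and an adaptive opponent can make its regret grow linearly. We show that, when all players follow it, the empirical distribution of play nevertheless converges almost surely to the set of correlated equilibria in \emph{every} finite game, at rate $O(\sqrt{\log n/n})$. Any revision probability strictly between $0$ and $1$ works, and both endpoints fail. The proof rests on a discrete Liouville theorem: the process preserves a measure given by the Markov chain tree formula, and this lets us apply martingale inequalities backwards in time. The result extends to arbitrary bounded penalty functions, and discounting past payoffs at rate $T$ costs an error $O(\sqrt T)$. The same method yields a payoff-based version that tolerates observation noise. It also shows that fictitious play attains Karlin's rate in every zero-sum game, up to a logarithm, when the order of moves is random.
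\end{abstract}

\maketitle

\section{Introduction}
\label{sec.intro}

A basic aim of the theory of learning in games is to find simple rules that lead to equilibrium when each player follows them independently. Nash equilibrium is out of reach for natural uncoupled dynamics in general \cite{HM03}, so positive results fall mostly into two groups. The first obtains Nash equilibria, or approximations of them, in special classes of games. The second obtains the correlated equilibria of Aumann \cite{Aum74} in every finite game.

In both groups, it is customary to keep players from simply choosing the action that looks best. In the penalty-regulated scheme of Coucheney, Gaujal and Mertikopoulos \cite{CGM15}, players discount past payoffs at a rate $T>0$ and choose through a smooth best response. This gives convergence to quantal response equilibria in potential games, even with noisy, payoff-based and asynchronous feedback. In general games, the procedures of Foster and Vohra \cite{FV97}, Fudenberg and Levine \cite{FL99} and Blum and Mansour \cite{BM07} randomize according to a fixed point that is recomputed at each stage. The regret matching procedure of Hart and Mas-Colell \cite{HM00} avoids this computation: a player moves from the current action to another one with probability proportional to the corresponding average regret. Its analysis, and that of its generalization by Cahn \cite{Cah04}, uses the fact that these probabilities change slowly.

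The most obvious rule, \emph{switch to the action with the largest regret}, is not covered by these arguments. Its switching probabilities can change completely from one stage to the next, and an opponent can exploit this (Example~\ref{ex.adaptive}). Best or better responses with inertia are known to converge in potential and weakly acyclic games; see Young \cite{You04} and Marden, Arslan and Shamma \cite{MAS09}. To our knowledge, no guarantee for this rule was known in general games.

Our first contribution is to show that inertia alone is enough. Suppose that, at every stage, each player tosses a coin and either keeps their current action or switches to the one they regret most, the regrets being those of \cite{HM00}. Then play converges to the set of correlated equilibria in every finite game. For instance, with fair coins and payoffs in $[0,1]$, the swap regret of a player with $m_k$ actions satisfies
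\begin{equation}
\label{eq.intro}
\Reg_k(n)\le 8\sqrt{n\,\big(2d\log(n+1)+\log(2/\delta)\big)}+m_k
\end{equation}
with probability at least $1-\delta$. Here $d$ is the number of action profiles, and it drops to $\sum_\ell m_\ell^2$ if the players start with small random biases. Theorem~\ref{thm.main} proves this for all revision probabilities in $(0,1)$, all bounded penalty functions and all discount rates.

Since the rule has no worst-case guarantee, the proof must use the joint dynamics. We start from the observation in \cite{CGM15} that the continuous-time learning dynamics preserve a volume form when $T=0$ and contract it when $T>0$. We show that the discrete, simultaneous and discontinuous process has an exact analogue of this property. As a result, an observer who sees the state of the process can hardly tell whether a given player has just revised their action. On the other hand, regret can only accumulate if payoffs are systematically higher just after a revision than at other times.

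Our second contribution is to apply this argument under weaker assumptions on information and timing:
\begin{enumerate}
\item If players observe only a noisy version of their own realized payoff, a greedy rule with occasional random trials still converges to the set of correlated equilibria in every finite game (Theorem~\ref{thm.bandit}).
\item If the order of moves in fictitious play is decided by coin tosses, the duality gap is $O(\sqrt{\log n/n})$ in every zero-sum game (Theorem~\ref{thm.FP}). For the deterministic process, the rate $n^{-1/2}$ conjectured by Karlin \cite{Kar59} is false \cite{DP14,Wan25}, and convergence can be polynomially slow with an arbitrarily small exponent \cite{ALW26}.
\end{enumerate}

\subsection{Paper outline and structure}

Section~\ref{sec.process} defines the learning process and gives two examples that delimit what can be proved. Section~\ref{sec.analysis} constructs the invariant measure, derives a concentration inequality in reverse time and proves the main theorem. Section~\ref{sec.algorithms} treats payoff-based learning and fictitious play.

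\subsection{Notational conventions}

We write $\Delta(\mathcal S)$ for the simplex of probability vectors on a finite set $\mathcal S$, and we identify $\alpha\in\mathcal S$ with the basis vector $e_\alpha$. Players are indexed by $k,\ell$, actions by $\alpha,\beta$, and stages by $t,n$. For a measure $\mu$ and a Markov kernel $P$, the measure $\mu P$ is $\int\mu(dz)P(z,\cdot)$. Inequalities between measures are meant setwise.

\subsection{Definitions from game theory}

A finite game has players $\play=\{1,\dots,N\}$, action sets $\act_k$ of size $m_k\ge2$, and payoff functions $u_k\colon\act\to[0,1]$, where $\act=\prod_k\act_k$. We put $M=\sum_k m_k$, and we write
\[
v_k(a)=\big(u_k(\beta;a_{-k})\big)_{\beta\in\act_k}
\]
for the payoff vector of player $k$ at the profile $a$.

Given a sequence of play $a(1),a(2),\dots$, the \emph{regret} of player $k$ for not having played $\beta$ in place of $\alpha$, and the \emph{swap regret} of that player, are
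\begin{align}
R_{k\alpha\beta}(n)&=\sum_{t\le n:\ a_k(t)=\alpha}\big[u_k(\beta;a_{-k}(t))-u_k(a(t))\big],\label{eq.regret}\\
\Reg_k(n)&=\sum_{\alpha\in\act_k}\max_{\beta\in\act_k}R_{k\alpha\beta}(n).\label{eq.swap}
\end{align}
Note that $0\le\Reg_k(n)\le n$. A distribution $p\in\Delta(\act)$ is an \emph{$\eps$-correlated equilibrium} if
\[
\sum_a p(a)\big[u_k(\varphi(a_k);a_{-k})-u_k(a)\big]\le\eps
\quad\text{for all $k$ and all $\varphi\colon\act_k\to\act_k$},
\]
and a \emph{correlated equilibrium} if this holds with $\eps=0$. The empirical distribution of $a(1),\dots,a(n)$ is an $\eps$-correlated equilibrium exactly when $\Reg_k(n)\le\eps n$ for all $k$. By compactness, it converges to the set of correlated equilibria if $\Reg_k(n)=o(n)$ for all $k$.

\section{Conditional reinforcement learning with inertia}
\label{sec.process}

As in \cite{CGM15}, each stage of learning consists of an assessment, in which scores are updated, and a choice, in which scores are turned into actions. There are three differences: scores are conditional on the action in use, the penalty may vanish, and players have inertia.

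\subsection{The assessment stage: conditional scores}

Player $k$ keeps a table $Y_k$ with one row $Y_{k\alpha}\in\R^{\act_k}$ for each action $\alpha\in\act_k$. After the profile $a(t)$ is played, only the row of the action in use is updated:
\begin{equation}
\label{eq.score}
Y_{k\alpha}(t)=
\begin{cases}
e^{-T}Y_{k\alpha}(t-1)+v_k(a(t))&\text{if }\alpha=a_k(t),\\
Y_{k\alpha}(t-1)&\text{otherwise.}
\end{cases}
\end{equation}
Here $T\ge0$ is the discount rate. If $T=0$ and $Y(0)=0$, then $Y_{k\alpha\beta}-Y_{k\alpha\alpha}=R_{k\alpha\beta}$, so the highest score in a row marks the largest regret.

\subsection{The choice stage: penalized and greedy responses}

\begin{definition}
\label{def.choice}
Let $h\colon\Delta(\act_k)\to[0,H]$ be a continuous function, called the \emph{penalty}. A \emph{choice map} is a measurable map $Q\colon\R^{\act_k}\to\Delta(\act_k)$ with
\[
Q(y)\in\argmax_{x\in\Delta(\act_k)}\{\langle x,y\rangle-h(x)\}\quad\text{for all }y.
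\]
It is \emph{greedy} if $h=0$ and $Q(y)$ is always a pure action; in this case we take $H=0$.
\end{definition}

Each player has a choice map $Q_{k\alpha}$ for each row, with a common bound $H$ on the penalties. The dependence on $\alpha$ allows, for example, ties to be broken in favor of the current action. Logit choice, at any fixed temperature, is another instance of the definition.

We need one property of choice maps: a player who could respond to a payoff vector \emph{after} adding it to the score would have little regret. This is the ``be the leader'' inequality \cite{Han57,KV05}, here with discounting.

\begin{lemma}
\label{lem.leader}
Let $y_0\in[0,1]^{\act_k}$ and $v_1,\dots,v_r\in\R^{\act_k}$, and put $y_s=e^{-T}y_{s-1}+v_s$ and $x_s=Q(y_s)$. Then, for every $\beta\in\act_k$,
\[
\sum_{s=1}^r\big[v_{s\beta}-\langle x_s,v_s\rangle\big]\le 1+H+HTr.
\]
\end{lemma}

\begin{proof}
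Let $\lambda=e^{-T}$ and $h^*(y)=\max_x\{\langle x,y\rangle-h(x)\}$. Since $h\ge0$ and $\lambda\le1$,
\[
h^*(y_s)=\langle x_s,v_s\rangle+\lambda\langle x_s,y_{s-1}\rangle-h(x_s)\le\langle x_s,v_s\rangle+\lambda h^*(y_{s-1}).
\]
Put $G_s=h^*(y_s)-y_{s\beta}$, so that $G_s\ge-H$ and $G_0\le1$. The last display gives
\[
v_{s\beta}-\langle x_s,v_s\rangle\le\lambda G_{s-1}-G_s\le G_{s-1}-G_s+(1-\lambda)H.
\]
Sum over $s$ and use $1-\lambda\le T$.
\end{proof}

\subsection{The learning process}

Each player $k$ has a \emph{revision probability} $\rho_k\in[0,1]$. Starting from an arbitrary fixed profile $a(1)$, play proceeds as follows, with all random draws made independently.

\begin{algo}[Conditional learning with inertia]
\label{algo.main}
At stage $t=1,2,\dots$, every player $k$ simultaneously:
\begin{enumerate}
\item plays $\alpha=a_k(t)$ and updates the scores by \eqref{eq.score};
\item computes $x_k(t)=Q_{k\alpha}(Y_{k\alpha}(t))$;
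\item tosses a coin $\sigma_k(t)\in\{0,1\}$ with $\prob(\sigma_k(t)=1)=\rho_k$;
\item draws $a_k(t+1)$ from $x_k(t)$ if $\sigma_k(t)=1$, and sets $a_k(t+1)=\alpha$ otherwise.
\end{enumerate}
\end{algo}

We consider two initializations, each with its own dimension parameter $d$:
\begin{enumerate}
\item[(I1)] $T=0$ and $Y(0)=0$. In this case, $d=|\act|$.
\item[(I2)] $T\ge0$ and the entries of $Y(0)$ are independent and uniform on $[0,1]$. In this case, $d=\sum_k m_k^2$.
\end{enumerate}
With greedy choice and (I1), Algorithm~\ref{algo.main} is the rule described in the introduction. In the next two examples there are two players with actions $\pm$, and a player who follows the algorithm uses this version of it, breaking ties in favor of the current action.

\begin{example}[Inertia is needed]
\label{ex.inertia}
Let $u_1=u_2=\one\{a_1=a_2\}$ and $a(1)=(+,-)$. If $\rho_1=\rho_2=1$, each row $\alpha$ only ever receives the payoff vector against $-\alpha$. Both players therefore switch at every stage, and $\Reg_k(n)=n$. If $\rho_1=\rho_2=0$, nobody moves, and again $\Reg_k(n)=n$.
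\end{example}

\begin{example}[The rule can be exploited]
\label{ex.adaptive}
Let $u_1=\one\{a_1=a_2\}$, $\rho_1\in(0,1)$ and $a_1(1)=+$. Player $2$ ignores the algorithm and repeats the following cycle: play $-$ once, then play $+$ up to and including the next stage at which player $1$ plays $+$. Each cycle starts with $a_1=+$ and $R_{1,+,-}=0$. This regret rises to $1$ in the first stage of the cycle and returns to $0$ in the last. In between, player $1$ spends some number $J$ of stages at $-$, each of which adds $1$ to $R_{1,-,+}$. Since $\ex J=\rho_1\cdot\rho_1^{-1}=1$ and the cycle has length $J+2$, we get $\Reg_1(n)/n\to1/3$ almost surely.
\end{example}

\begin{remark}[Links with existing procedures]
One learner per action is also the architecture of \cite{FL99,BM07}. There, the learners must have no regret against arbitrary opponents, and the player samples from a stationary distribution of the matrix formed by their recommendations. Algorithm~\ref{algo.main} takes a single lazy step of this matrix, as regret matching does \cite{HM00}. Unlike in regret matching, the matrix need not vary slowly.
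\end{remark}

\section{Long-run regret analysis}
\label{sec.analysis}

\subsection{Incompressibility}

The invariant measure is built from the following form of the Markov chain tree theorem; see Anantharam and Tsoucas \cite{AT89}. For a deterministic matrix $q$, its proof is the familiar reason why rotor-router walks can be reversed \cite{HLM08}.

\begin{lemma}
\label{lem.tree}
Let $q$ be a stochastic matrix on a finite set $\mathcal S$. Let $\tau\colon\mathcal S\to\mathcal S$ be a random map whose values $\tau(\alpha)\sim q(\alpha,\cdot)$ are independent, and put
\[
w_q(\alpha)=\prob(\text{every orbit of $\tau$ visits }\alpha).
\]
Then:
\begin{enumerate}
\item $w_q(\alpha)$ does not depend on the row $q(\alpha,\cdot)$.
\item $\sum_\alpha w_q(\alpha)\,q(\alpha,\beta)=w_q(\beta)$ for every $\beta\in\mathcal S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E_\alpha$ be the event that every orbit visits $\alpha$, where an orbit includes its starting point. This event is determined by the values of $\tau$ outside $\alpha$. This proves the first claim, and it also gives $w_q(\alpha)q(\alpha,\beta)=\prob(E_\alpha\cap\{\tau(\alpha)=\beta\})$.

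Now, $E_\alpha$ says that $\tau$ has exactly one cycle and that $\alpha$ lies on it. A point of a cycle has exactly one predecessor on that cycle. Hence the events $E_\alpha\cap\{\tau(\alpha)=\beta\}$, $\alpha\in\mathcal S$, form a partition of $E_\beta$.
\end{proof}

Stationarity is the usual use of these weights. For us, the first property is just as important, because the only row that a player updates is the one on which the weight of the current action does not depend.

To deal with rows that have not yet been used, we add to the state a counter $\nu_{k\alpha}\in\{0,1,\dots\}$ of the number of updates of each row. A \emph{state} is thus a triple $z=(Y,\nu,a)$. It defines a stochastic matrix $q_k$ on $\act_k$ for each player:
\begin{equation}
\label{eq.q}
q_k(\alpha,\cdot)=
\begin{cases}
Q_{k\alpha}(Y_{k\alpha})&\text{if }\nu_{k\alpha}\ge1,\\
e_{a_k(1)}&\text{if }\nu_{k\alpha}=0,
\end{cases}
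\end{equation}
where $a(1)$ is the fixed initial profile. A player consults a row only after updating it, so the second line of \eqref{eq.q} has no effect on play.

Under (I2), let $\vol$ be Lebesgue measure on the space $\R^d$ of score tables. Under (I1), let it be the counting measure on the countable set of tables whose entries are integer combinations of payoffs. Our reference measure on states is
\begin{equation}
\label{eq.mu}
\mu(dY,\nu,a)=\prod_{k}w_{q_k}(a_k)\ \vol(dY),
\end{equation}
with counting measure in $\nu$ and $a$. The process is composed of two kinds of steps:
\begin{itemize}
\item An \emph{assessment step} is given by a set $E$ of players and by vectors $\hat v_k(a)\in\R^{\act_k}$, $k\in E$, that depend on the state only through $a$. For each $k\in E$ and $\alpha=a_k$, it replaces $Y_{k\alpha}$ by $e^{-T}Y_{k\alpha}+\hat v_k(a)$ and adds $1$ to $\nu_{k\alpha}$. Under (I1) we only use $\hat v_k=v_k$.
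\item A \emph{revision} of player $k$ replaces $a_k$ by a draw from $q_k(a_k,\cdot)$.
\end{itemize}

\begin{proposition}
\label{prop.Liouville}
The measure $\mu$ has the following properties:
\begin{enumerate}
\item If $P$ is an assessment step, then $\mu P\le e^{TM}\mu$.
\item If $P$ is a revision, then $\mu P=\mu$.
\item The law of the initial state $(Y(0),0,a(1))$ is at most $\mu$.
\item The states that Algorithm~\ref{algo.main} can reach after $n\ge1$ assessment steps lie in a set $K_n$ with $\mu(K_n)\le(n+1)^{2d}$.
\end{enumerate}
\end{proposition}

\begin{proof}
An assessment step does not change $a$. For fixed $a$, it is injective in $\nu$, and it acts on $Y$ by an invertible affine map with determinant $\exp(-T\sum_{k\in E}m_k)\ge e^{-TM}$. Under (I1), this map is a translation and preserves the counting measure. The step changes only row $a_k$ of each $q_k$, so it leaves all the weights $w_{q_k}(a_k)$ unchanged by Lemma~\ref{lem.tree}(1). This proves the first claim.

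A revision of player $k$ changes neither $(Y,\nu)$ nor $a_{-k}$, so the second claim is Lemma~\ref{lem.tree}(2).

At the initial state, every row of $q_k$ points to $a_k(1)$, so all the weights equal $1$. The law of $Y(0)$ is at most $\vol$ under both initializations, and the third claim follows.

For the last claim, recall that the weights are at most $1$. Under (I1), the pair $(Y,\nu)$ is determined by the number of times that each profile has been played. Hence $\mu(K_n)\le(n+1)^{|\act|}|\act|\le(n+1)^{2d}$. Under (I2), we have $Y\in[0,n+1]^d$ and $\nu\in\{0,\dots,n\}^M$, while $|\act|\le2^M$ and $M\le d/2$. Hence $\mu(K_n)\le(n+1)^{d+2M}\le(n+1)^{2d}$.
\end{proof}

\begin{remark}
Proposition~\ref{prop.Liouville} is a discrete counterpart of the volume formula of \cite{CGM15}, where the contraction rate is $T\sum_k(m_k-1)$. In discrete time, volume preservation is usually obtained by letting players update in turn, as in Bailey, Gidel and Piliouras \cite{BGP20}. Here it holds under simultaneous play, because the scores are conditional.
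\end{remark}

\subsection{Concentration in reverse time}

Consider a process $Z(0),\dots,Z(n)$ driven by random inputs $\omega(1),\dots,\omega(n)$. By this we mean that $\omega(t)$ is independent of all earlier states and inputs and that, given these and $\omega(t)$, the state $Z(t)$ has law $P_{t,\omega(t)}(Z(t-1),\cdot)$ for some family of kernels $P_{t,\omega}$.

The input $\omega(t)$ is independent of $Z(t-1)$, but it is not independent of $Z(t)$. The next lemma shows that, for an incompressible process, we may treat it as if it were, at the price of the volume of the set of final states.

\begin{lemma}
\label{lem.reverse}
Let $\mu$ be a $\sigma$-finite measure such that the law of $Z(0)$ is at most $\mu$ and $\mu P_{t,\omega}\le e^c\mu$ for all $t$ and $\omega$. Assume that $Z(n)\in K$ almost surely. Let $f_t(\omega,z)$ be measurable functions with $|f_t|\le B$ and $\ex[f_t(\omega(t),z)^2]\le V$ for every fixed $z$, and put $\bar f_t(z)=\ex[f_t(\omega(t),z)]$. Then, for $0<L\le nV/B^2$,
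\[
\prob\Big(\sum_{t=1}^n\big[f_t(\omega(t),Z(t))-\bar f_t(Z(t))\big]\ge2\sqrt{nVL}\Big)\le\mu(K)\,e^{cn-L}.
\]
\end{lemma}

\begin{proof}
Let $\theta=\sqrt{L/(nV)}$, so that $\theta B\le1$, and put
\[
g_t(\omega,z)=\exp\big(\theta[f_t(\omega,z)-\bar f_t(z)]-\theta^2V\big).
\]
Since $e^x\le1+x+x^2$ for $|x|\le1$, we have $\ex[g_t(\omega(t),z)]\le1$ for every fixed $z$. Define the measures
\[
\mu_t(A)=\ex\Big[\one\{Z(t)\in A\}\prod_{s\le t}g_s(\omega(s),Z(s))\Big].
\]
We claim that $\mu_t\le e^{ct}\mu$. This holds for $t=0$. If it holds for $t-1$, then, with $\ex$ denoting the expectation over $\omega=\omega(t)$,
\[
\mu_t(A)=\ex\int_A g_t(\omega,z)\,(\mu_{t-1}P_{t,\omega})(dz)
\le e^{ct}\int_A\ex[g_t(\omega,z)]\,\mu(dz)\le e^{ct}\mu(A).
\]
Thus $\ex\prod_{t\le n}g_t(\omega(t),Z(t))=\mu_n(K)\le e^{cn}\mu(K)$. On the event in the statement, this product is at least $\exp(2\theta\sqrt{nVL}-n\theta^2V)=e^L$, so Markov's inequality concludes the proof.
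\end{proof}

We will pair Lemma~\ref{lem.reverse} with the standard forward inequality, which follows from the same exponential estimate. If $X(t)$ is adapted to a filtration $\filter_t$, with $|X(t)|\le B$ and $\ex[X(t)^2\mid\filter_{t-1}]\le V$, then, for $0<L\le nV/B^2$,
\begin{equation}
\label{eq.forward}
\prob\Big(\sum_{t=1}^n\big(\ex[X(t)\mid\filter_{t-1}]-X(t)\big)\ge2\sqrt{nVL}\Big)\le e^{-L}.
\end{equation}

\begin{remark}
Combining a forward and a backward martingale is an idea of Lyons and Zheng \cite{LZ88}. When the steps are bijections of a countable set, Lemma~\ref{lem.reverse} amounts to running the process backwards from each possible final state and taking a union bound. It is then similar to the description-length bounds of adaptive data analysis \cite{DFH15}.
\end{remark}

\subsection{Convergence to correlated equilibrium}

We can now prove our main result.

\begin{theorem}
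\label{thm.main}
Let the players of a finite game follow Algorithm~\ref{algo.main} with initialization \textup{(I1)} or \textup{(I2)}. Let $k$ be a player with $0<\rho_k<1$, and put $\kappa_k=\rho_k(1-\rho_k)$. Then, for every $n\ge1$ and $\delta\in(0,1)$, with probability at least $1-\delta$,
\begin{equation}
\label{eq.main}
\Reg_k(n)\le4\sqrt{nL/\kappa_k}+m_k(1+H)+HTn,
\end{equation}
where $L=2d\log(n+1)+TMn+\log(2/\delta)$.
\end{theorem}

\begin{proof}
We may assume that $L\le n\kappa_k$, since otherwise the right-hand side of \eqref{eq.main} exceeds $n$. Put
\[
D(t)=\langle x_k(t),v_k(a(t))\rangle-u_k(a(t)).
\]
Applying Lemma~\ref{lem.leader} to each of the $m_k$ rows of player $k$ and summing, we get
\begin{equation}
\label{eq.reduction}
\Reg_k(n)\le\sum_{t=1}^nD(t)+m_k(1+H)+HTn.
\end{equation}
To bound the sum, we estimate the variables
\[
X(t)=\big(\sigma_k(t)-\rho_k\big)\,u_k\big(a_k(t+1);a_{-k}(t)\big)
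\]
in both directions of time.

\smallskip
\emph{Forward in time.} Let $\filter_{t-1}$ be generated by everything that happens before the coins of stage $t$ are tossed. If $\sigma_k(t)=1$, the action $a_k(t+1)$ is drawn from $x_k(t)$; otherwise it equals $a_k(t)$. Hence
\[
\ex[X(t)\mid\filter_{t-1}]=\rho_k(1-\rho_k)\langle x_k(t),v_k(a(t))\rangle-(1-\rho_k)\rho_k\,u_k(a(t))=\kappa_kD(t).
\]
Also, $|X(t)|\le1$ and $\ex[X(t)^2\mid\filter_{t-1}]\le\kappa_k$. By \eqref{eq.forward}, outside an event of probability $e^{-L}\le\delta/2$,
\begin{equation}
\label{eq.fwd}
\kappa_k\sum_{t=1}^nD(t)\le\sum_{t=1}^nX(t)+2\sqrt{n\kappa_kL}.
\end{equation}

\smallskip
\emph{Backward in time.} Each player's choice depends only on that player's own table, action and random draws, so we may list the choices of a stage in any order. We list that of player $k$ first. Let $Z(0)$ be the initial state, and let $Z(t)$ be the state at stage $t$ after the choice of player $k$ and before the choices of the others. Its action profile is $(a_k(t+1);a_{-k}(t))$.

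This process is driven by the inputs $\omega(t)=\sigma_k(t)$. Indeed, $Z(t)$ is obtained from $Z(t-1)$ by three operations:
\begin{enumerate}
\item the choices of the players $\ell\ne k$ at stage $t-1$ (if $t\ge2$), each of which is a mixture of a revision and the identity;
\item the assessment step of stage $t$;
\item a revision of player $k$ if $\sigma_k(t)=1$, and the identity if $\sigma_k(t)=0$.
\end{enumerate}
By Proposition~\ref{prop.Liouville}, the hypotheses of Lemma~\ref{lem.reverse} hold with $c=TM$ and $K=K_n$.

For $z=(Y,\nu,a)$, let $f(\sigma,z)=(\sigma-\rho_k)u_k(a)$. Then $X(t)=f(\sigma_k(t),Z(t))$. For fixed $z$, the variable $f(\sigma_k(t),z)$ is bounded by $1$, has mean zero, and has second moment at most $\kappa_k$. Therefore, outside an event of probability $(n+1)^{2d}e^{TMn-L}=\delta/2$,
\begin{equation}
\label{eq.bwd}
\sum_{t=1}^nX(t)\le2\sqrt{n\kappa_kL}.
\end{equation}
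Together, \eqref{eq.fwd} and \eqref{eq.bwd} give $\sum_tD(t)\le4\sqrt{nL/\kappa_k}$, and \eqref{eq.reduction} completes the proof.
\end{proof}

Taking $\delta=(n+1)^{-2}$ and applying the Borel--Cantelli lemma, we obtain:

\begin{corollary}
\label{cor.CE}
Suppose that $0<\rho_k<1$ for all $k$. Then, in every finite game, the following hold almost surely:
\begin{enumerate}
\item If $T=0$, then $\Reg_k(n)=O(\sqrt{n\log n})$ for all $k$. In particular, the empirical distribution of play converges to the set of correlated equilibria.
\item If $T>0$, then $\limsup_n\Reg_k(n)/n\le4\sqrt{TM/\kappa_k}+HT$ for all $k$.
\end{enumerate}
\end{corollary}

The two terms in the second bound have different origins. The term $HT$ is the bias caused by the penalty, and it vanishes under greedy choice. The term of order $\sqrt T$ comes from the contraction of volume.

\begin{remark}[Heterogeneous opponents]
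For the players $\ell\ne k$, the proof uses only Proposition~\ref{prop.Liouville}. Hence \eqref{eq.main} remains true if they use arbitrary measurable maps $Q_{\ell\alpha}\colon\R^{\act_\ell}\to\Delta(\act_\ell)$, optimizing or not, and arbitrary revision probabilities in $[0,1]$.
\end{remark}

\begin{remark}[Changing payoffs]
Under (I2), the payoff functions may depend on $t$, provided that they are fixed in advance. The proof is unchanged, because Lemma~\ref{lem.reverse} allows time-dependent kernels and test functions. With $N=1$ and $T=0$, the greedy rule with a fair coin therefore has swap regret $O(m_1\sqrt{n\log n})$, with high probability, against any oblivious sequence of payoff vectors. Example~\ref{ex.adaptive} shows how an adaptive opponent defeats the rule.
\end{remark}

\begin{remark}[The exponent]
The exponent $1/2$ in Theorem~\ref{thm.main} cannot be lowered. Take two greedy players with actions $\pm1$, initialization (I1), $u_1=\one\{a_1=a_2\}$ and $u_2=0$. Let player $2$ break ties by switching, with $\rho_2=1/2$. For $t\ge2$, the action $a_2(t)$ is then uniform and independent of the past and of $a_1(t)$. Comparing with the best constant action gives $\ex\Reg_1(n)\ge\frac12\ex|\sum_{t\le n}a_2(t)|-\frac12$, which is of order $\sqrt n$.
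\end{remark}

\section{Payoff-based and asynchronous algorithms}
\label{sec.algorithms}

Algorithm~\ref{algo.main} assumes that players know the payoffs of the actions that they did not play. We first remove this assumption. We then turn to fictitious play, where the scores are unconditional and players move one at a time.

\subsection{Payoff-based learning}

Suppose that, when the profile $b$ is played at stage $t$, player $k$ observes only the number $U_k(b,\xi(t))\in[0,1]$. Here the $\xi(t)$ are i.i.d.\ noise variables, possibly shared among the players, and $\ex\,U_k(b,\xi(t))=u_k(b)$.

Each player now holds a \emph{baseline} action $a_k(t)$ and learns only from occasional random trials. Payoff-based learning of correlated equilibria through importance-weighted estimates goes back to Hart and Mas-Colell \cite{HM01}. What is new in the procedure below is that the choice is greedy.

\begin{algo}[Greedy learning from trials]
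\label{algo.bandit}
Take $T=0$, greedy choice maps and initialization (I2), and put $\eps_t=t^{-1/3}$. At stage $t$, each player $k$ independently makes a trial with probability $\eps_t$.
\begin{enumerate}
\item A player who makes no trial plays $a_k(t)$ and changes nothing.
\item A player who makes a trial plays a uniformly random action $\beta_k(t)$ and observes the resulting payoff $\hat u_k(t)$. With $\alpha=a_k(t)$, the player adds $\hat u_k(t)/\eps_t$ to the entry $\beta_k(t)$ of the row $Y_{k\alpha}$, and then sets $a_k(t+1)=Q_{k\alpha}(Y_{k\alpha})$.
\end{enumerate}
\end{algo}

Several players may make trials at the same stage, and no player needs to know anything about the others. Regret is measured on the profiles $b(t)$ that are actually played.

\begin{theorem}
\label{thm.bandit}
Let the players of a finite game follow Algorithm~\ref{algo.bandit}. For every player $k$, every $n\ge1$ and every $\delta\in(0,1)$, with probability at least $1-\delta$,
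\[
\Reg_k(n)\le\big(4\sqrt{m_kL}+10N\big)\,n^{2/3},
\]
where $L=3d\log(n+1)+\log(3/\delta)$ and $d=\sum_\ell m_\ell^2$. In particular, the empirical distribution of play converges almost surely to the set of correlated equilibria.
\end{theorem}

\begin{proof}
We may assume that $L\le n^{2/3}/m_k$, since otherwise the bound exceeds $n$. Let $E(t)$ be the set of players who make a trial at stage $t$, and let $\omega(t)=(E(t),\beta(t),\xi(t))$. For $\omega=(E,\beta,\xi)$, write $b(\omega,a)$ for the profile that equals $\beta$ on $E$ and $a$ elsewhere. Only the players in $E(t)$ change their baseline, so
\begin{equation}
\label{eq.same}
b(t)=b(\omega(t),a(t))=b(\omega(t),a(t+1)).
\end{equation}

Let $Z(t)$ be the state at the end of stage $t$. Its action profile is $a(t+1)$. For fixed $\omega$, a stage consists of an assessment step followed by revisions of the players in $E$. By Proposition~\ref{prop.Liouville}, Lemma~\ref{lem.reverse} applies with $c=0$. After $n$ stages, all scores lie in $[0,1+n^{4/3}]$, so we may take $\mu(K)\le(n+1)^{4d/3+2M}\le(n+1)^{3d}$.

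For a map $\varphi\colon\act_k\to\act_k$, define
\[
f_t^\varphi(\omega,a)=\eps_t^{-1}\,\one\{k\in E,\ \beta_k=\varphi(a_k)\}\;U_k(b(\omega,a),\xi).
\]
Lemma~\ref{lem.leader}, applied to each row of player $k$, and \eqref{eq.same} give
\begin{equation}
\label{eq.bandit-leader}
\sum_{t=1}^nf_t^\varphi(\omega(t),a(t))\le\sum_{t=1}^nf_t^{\mathrm{id}}(\omega(t),a(t+1))+m_k.
\end{equation}

Fix $a$ and $t\le n$. The variable $f_t^\varphi(\omega(t),a)$ lies in $[0,n^{1/3}]$, and its mean $\bar f_t^\varphi(a)$ is at most $1/m_k$. Its second moment is therefore at most $n^{1/3}/m_k$. Since the probability that another player makes a trial is at most $N\eps_t$, we also have
\begin{equation}
\label{eq.bias}
\big|m_k\bar f_t^\varphi(a)-u_k(\varphi(a_k);a_{-k})\big|\le N\eps_t.
\end{equation}

Take $B=n^{1/3}$ and $V=n^{1/3}/m_k$, so that $L\le nV/B^2$. Apply \eqref{eq.forward} to the left-hand side of \eqref{eq.bandit-leader} for each of the $m_k^{m_k}\le(n+1)^d$ maps $\varphi$, and apply Lemma~\ref{lem.reverse} to the right-hand side. With probability at least $1-2\delta/3$, we get for all $\varphi$
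\[
\sum_{t=1}^n\bar f_t^\varphi(a(t))\le\sum_{t=1}^n\bar f_t^{\mathrm{id}}(a(t+1))+4n^{2/3}\sqrt{L/m_k}+m_k.
\]
Multiply by $m_k$, use \eqref{eq.bias} and $\sum_{t\le n}\eps_t\le\frac32n^{2/3}$, and shift the index of the last sum by one. This yields
\[
\sum_{t=1}^n\big[u_k(\varphi(a_k(t));a_{-k}(t))-u_k(a(t))\big]\le\big(4\sqrt{m_kL}+3N\big)n^{2/3}+m_k^2+1.
\]

It remains to replace $a(t)$ by $b(t)$. This increases the left-hand side by at most $2J$, where $J$ is the number of stages $t\le n$ with $E(t)\ne\varnothing$. The variable $J$ is a sum of independent indicators with $\ex J\le\frac32Nn^{2/3}$, so $\ex\,e^J\le\exp((e-1)\ex J)$. Hence $J\le2.6Nn^{2/3}+L$ with probability at least $1-\delta/3$. Finally, $m_k^2+1+2L\le3L\le\frac32n^{2/3}$, and the stated bound follows. Almost sure convergence follows as in Corollary~\ref{cor.CE}.
\end{proof}

\subsection{Fictitious play with a random order of moves}

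Consider a two-player zero-sum game in which player $1$ maximizes and player $2$ minimizes a payoff $u$ with values in $[0,1]$, extended bilinearly. Fix any selections
\[
\br_1(c_2)\in\argmax_\alpha u(\alpha,c_2),\qquad\br_2(c_1)\in\argmin_\beta u(c_1,\beta),
\]
defined for all $c_k\in\Z^{\act_k}$. In Brown's fictitious play \cite{Bro51}, each player repeatedly adds to their vector of action counts a best response to the counts of the opponent. Robinson \cite{Rob51} proved convergence, and her argument gives the rate $n^{-1/(m_1+m_2-2)}$ \cite{Sha58}. We change only the order of moves.

\begin{algo}[Fictitious play in random order]
\label{algo.FP}
Start with $c_1=0$ and $c_2=0$. At each stage, a fair coin selects one player $k$, who replaces $c_k$ by $c_k+e_\alpha$, where $\alpha=\br_k(c_{-k})$.
\end{algo}

Let $\bar x_k(n)$ be the vector $c_k$ after $n$ stages, normalized to sum to one. The duality gap is
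\[
\Gap(n)=\max_\alpha u(\alpha,\bar x_2(n))-\min_\beta u(\bar x_1(n),\beta)\in[0,1],
\]
and we set $\Gap(n)=1$ if some player has not yet moved.

\begin{theorem}
\label{thm.FP}
In every zero-sum game, for every $n\ge1$ and $\delta\in(0,1)$, Algorithm~\ref{algo.FP} satisfies
\[
\Gap(n)\le8\sqrt{\frac{(m_1+m_2)\log(n+1)+\log(3/\delta)}{n}}
\]
with probability at least $1-\delta$.
\end{theorem}

\begin{proof}
Let $L$ be the numerator under the square root. We may assume that $L\le n/64$. Let $Z(t)=(c_1,c_2)$ be the state after $t$ stages, and let $s(t)=1$ if player $2$ moves at stage $t$ and $s(t)=-1$ otherwise. A move translates one count vector by an amount that depends only on the other, so it is a bijection of $\Z^{\act_1}\times\Z^{\act_2}$. Hence Lemma~\ref{lem.reverse} applies with the counting measure, $c=0$ and $K=\{0,\dots,n\}^{m_1+m_2}$.

For $z=(c_1,c_2)$, put
\[
W(z)=\max_\alpha u(\alpha,c_2)-\min_\beta u(c_1,\beta),\qquad F(z)=u(\br_1(c_2),\br_2(c_1)).
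\]
Suppose that player $2$ moves at stage $t$, adding the action $\beta$, and let $\alpha$ be the best response to the new counts. Then the maximum in $W$ increases by at most $u(\alpha,\beta)=F(Z(t))$, and the minimum does not change. Symmetrically, a move of player $1$ increases the minimum by at least $F(Z(t))$. Therefore
\[
W(Z(n))\le\sum_{t=1}^ns(t)F(Z(t)).
\]
By Lemma~\ref{lem.reverse} with $B=V=1$, this sum is at most $2\sqrt{nL}$ with probability at least $1-\delta/3$.

By \eqref{eq.forward}, the sum $S=\sum_{t\le n}s(t)$ satisfies $|S|\le2\sqrt{nL}\le n/4$ with probability at least $1-2\delta/3$. The two players have moved $(n\mp S)/2$ times. Rescaling their count vectors to total mass $n/2$ thus changes each term of $W$ by at most $|S|/2$. On the intersection of the two events,
\[
\tfrac n2\Gap(n)\le W(Z(n))+|S|\le4\sqrt{nL}.\qedhere
\]
\end{proof}

\subsection{Discussion}

We close with some comments on the scope of these results.

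\begin{itemize}
\item Our guarantees hold in every finite game, but they concern the empirical distribution of play. They complement the convergence of the strategies themselves that \cite{CGM15} obtains in potential games.

\item Algorithms that combine regularization with optimism reach equilibrium faster in self-play; see for instance \cite{AFK22} for swap regret and \cite{SP26} for external regret. We do not improve on those rates. Theorem~\ref{thm.main} shows instead that convergence to correlated equilibrium, at rate $n^{-1/2}$ up to a logarithm, needs no regularization at all. The greedy rule uses one coin toss and $O(m_k)$ operations per stage.

\item We do not know whether the factor $\sqrt{\log n}$ in \eqref{eq.intro} is needed for bounds in expectation, or whether a player's bound must depend on the sizes of the opponents' tables. Our proof also does not cover delayed payoffs, or unconditional scores under simultaneous play. In both cases, the steps of the process can merge distinct states, so the argument for Proposition~\ref{prop.Liouville} no longer applies.
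\end{itemize}

\end{document}
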